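\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Tm}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Sharp Bounds on the Bulk Burning Rate in Incompressible Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a reacting and diffusing scalar carried by a prescribed
incompressible flow. We remove the geometric hypotheses from the linear
lower bound on the bulk burning rate in percolating flows, and show that
percolation is also necessary for linear enhancement by stationary ergodic
flows in a strip. For periodic flows in any dimension and ignition
reactions, the bulk burning rate is comparable to the mean absolute
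displacement of a passive particle during one reaction time. The constants
do not depend on the flow, which may vary in time arbitrarily. For steady
flows we obtain a corresponding law for Arrhenius and power type reactions.
Finally, we prove that the ratio of the burning rate to the amplitude has a
limit for every steady periodic flow and every combustion type reaction,
and we determine when this limit is positive.
\end{abstract}

\section{Introduction}

A flame in a moving fluid usually consumes fuel faster than a flame in a
fluid at rest. The flow carries hot material ahead of the front and cold
material behind it, and so enlarges the region where the reaction takes
place. We ask which flows make this effect as large as possible, and which
feature of a given flow determines its size.

We measure length and time in units of the laminar front width and the
reaction time. The temperature $0\le T\le1$ then solves
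\begin{equation}\label{eq}
T_t+u\cdot\nabla T=\Delta T+f(T)
\end{equation}
in a cylinder $\Omega=\R\times\omega\subset\R^d$, $d\ge2$. The cross-section
$\omega$ is either a smooth bounded domain, with Neumann conditions for $T$
and $u$ tangent to the boundary, or a torus. Integrals over $\omega$ and
$\Omega$ are divided by $|\omega|$. The flow is continuous, bounded and
uniformly Lipschitz in $x$, and
\[
\nabla\cdot u=0,\qquad \int_\omega u_1=0 .
\]
The reaction has Lipschitz constant $L$ and is of combustion type: for some
$\theta\in[0,1)$,
\[
f=0\ \hbox{on }[0,\theta]\cup\{1\},\qquad f>0\ \hbox{on }(\theta,1),\qquad
f\ \hbox{is non-increasing near }1 .
\]
It is of ignition type if $\theta>0$. If $\theta=0$ we assume
$f\in C^{1,\nu}$ for some $\nu>0$. This case includes the KPP reactions,
$f(T)\le f'(0)T$, and the Arrhenius reaction $(1-T)e^{-a/T}$. The initial
data $T_0$ agree outside a bounded set with $\chi=1_{\{x_1<0\}}$. The bulk
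burning rate of Constantin, Kiselev, Oberman and Ryzhik \cite{CKOR} and its
averages are
\[
V(t)=\int_\Omega T_t=\int_\Omega f(T),\qquad
\langle V\rangle_t=\frac1t\int_0^tV(r)\,dr,\qquad
\langle V\rangle_\infty=\liminf_{t\to\infty}\langle V\rangle_t .
\]
For a steady periodic flow, $\langle V\rangle_t$ tends to the unique or
minimal speed $c^*(u)$ of pulsating fronts.

The main result of \cite{CKOR} concerns concave KPP reactions in a
two-dimensional strip. It bounds $\langle V\rangle$ from below by a multiple
of the amplitude of the flow, if there are tubes of streamlines running
from end to end in both directions. The tubes must carry uniformly regular
orthogonal coordinates, and their weighted areas must stay in a fixed
proportion along the strip. Kiselev and Ryzhik \cite{KR} extended the bound
to other reactions.

Later work dealt mostly with steady periodic flows. For KPP reactions,
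Berestycki, Hamel and Nadirashvili \cite{BHN2} characterized linear
enhancement in terms of first integrals, and Zlato\v s \cite{Z1} found
$\lim_{A\to\infty}c^*(Au)/A$. Both results use an eigenvalue formula that is
not available for other reactions. For those, Hamel and Zlato\v s \cite{HZ}
proved that the limit exists for shear flows; see \cite{DZZ} for bistable
fronts in shear flows. In two dimensions $c^*(u)$ is comparable to the
square root of the effective diffusivity, for KPP reactions by \cite{NR,RZ}
and for all combustion reactions by \cite{Z2}. It is also shown in
\cite{Z2} that this law is false for $d\ge3$. To our knowledge no
replacement has been found.

Our first result needs no periodicity and no assumption on the shape of
the streamlines. Let $C_\omega$ be the Poincar\'e constant of $\omega$ and
$K_u=1+C_\omega\|u_1\|_\infty$.

\begin{thm}\label{t1}
Let $u$ be steady, and let $w$ be a Lipschitz function with
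$u\cdot\nabla w=0$, $|w|\le1$ and $|\nabla w|\le1$. Its flux
${\cal F}(w)=\int_\omega u_1w$ is independent of $x_1$, and
\[
\langle V\rangle_t\ge C^{-1}|{\cal F}(w)|-\frac{\|T_0-\chi\|_1}{t}
-\frac{4K_u}{\sqrt t},
\]
where $C$ depends only on $f$.
\end{thm}

In the strip $\R\times[0,H]$ write $u=(\partial_2\Psi,-\partial_1\Psi)$,
with $\Psi=0$ on the walls. Define the percolation level
\[
\Phi=\inf_\ell\max_\ell|\Psi|,
\]
where $\ell$ runs over paths joining the two walls. A single streamline that
connects the ends of the strip, and on which $\Psi\ne0$, makes $\Phi$
positive.

\begin{thm}\label{t2}
Consider (\ref{eq}) in the strip with the steady flow $Au$, $A>0$. There is
$C=C(f)$ such that
\[
\langle V\rangle_\infty\ge C^{-1}A\,\frac\Phi H
\min\Big(1,\frac\Phi{\|u\|_\infty}\Big).
\]
If $u$ is random, and stationary and ergodic in $x_1$, then almost surely
\[
\limsup_{A\to\infty}\ \limsup_{t\to\infty}\frac{\langle V\rangle_t}A\le C\Phi .
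\]
Such a flow therefore enhances burning linearly if and only if $\Phi>0$.
\end{thm}

We next determine the order of the burning rate at every amplitude. Call a
flow periodic if $\omega$ is the unit torus and $u$ has period one in
$x_1$. No condition is placed on its dependence on time. Release a particle
at time $t$ from a uniformly distributed point of the period cell, and let
it move by $dX=u(X,r)\,dr+\sqrt2\,dB_r$, where $B$ is a Brownian motion. Let
$\xi(t)$ be its displacement along $x_1$ between times $t$ and $t+1$, and
put
\[
\Lambda(t)=\E|\xi(t)| .
\]

\begin{thm}\label{t3}
There is $C=C(f,d)$ such that for every periodic flow, as $t\to\infty$,
\[
\langle V\rangle_t\ge C^{-1}\langle\Lambda\rangle_t-o(1).
\]
If $f$ is of ignition type, then also
$\langle V\rangle_t\le C\langle\Lambda\rangle_t+o(1)$.
\end{thm}

The square root of the effective diffusivity measures the $L^2$ norm of
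$\xi$, whereas an ignition front responds to its $L^1$ norm. Without an
ignition temperature, rare long flights matter more, and the reaction
selects the norm. For a steady flow set
\[
\Theta(p)=\sup\{\eta\le1:\ f\le p\hbox{ on }[0,\eta]\},\qquad
\|\xi\|_f=\sup_{\Pm(\A)>0}\frac{\E[\xi;\A]}{\Theta(\Pm(\A))},
\]
where $\E[\xi;\A]$ is the integral of $\xi$ over the event $\A$. Steady
periodic flows are always assumed to be $C^{1,\nu}$.

\begin{thm}\label{t4}
Let $\theta=0$, and let $f(T)/T^m$ be non-decreasing near $0$ for some
$m>1$. There is $C=C(f,d)$ such that $c^*(u)\le C\|\xi\|_f$ for every steady
periodic flow. If in addition $f(T)=O(T^{d/2})$, then
\[
C^{-1}\|\xi\|_f\le c^*(u)\le C\|\xi\|_f .
\]
\end{thm}

For ignition reactions $\|\xi\|_f$ is comparable to $\Lambda$, so the same
formula holds by Theorem \ref{t3}. For the Arrhenius reaction $\Theta(p)$ is
comparable to $1/\log(e/p)$, and the formula holds in all dimensions. For
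$f=T^m(1-T)$ the quantity $\|\xi\|_f$ is equivalent to the weak
$L^{m/(m-1)}$ norm of $\xi_+$. This exponent also governs the existence of
fronts for one-dimensional equations with nonlocal dispersal \cite{AC}.

Our last result gives exact asymptotics. Let
\[
\I=\{w\in H^1(\Tm^d):\ u\cdot\nabla w=0\}.
\]

\begin{thm}\label{t5}
For every steady periodic flow in any dimension, and every combustion type
reaction, the limit
\[
\gamma^*=\lim_{A\to\infty}\frac{c^*(Au)}A
\]
exists. It is positive if and only if $\int_{\Tm^d}u_1w\ne0$ for some
$w\in\I$.
\end{thm}

This contains the existence of the limit in both \cite{Z1} (KPP reactions)
and \cite{HZ} (shear flows). In Section \ref{strong} we identify $\gamma^*$
as the least admissible speed of a limit problem posed on $\I$.

Some cases remain outside these results. We do not prove the lower bound
of Theorem \ref{t4} when $f$ vanishes more slowly than $T^{d/2}$; for $d=3$
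this excludes no $C^2$ reaction with $f'(0)=0$. When $f'(0)>0$, the reaction
lies between two KPP reactions, and the order of $c^*$ is already given by
the eigenvalue formula of \cite{BHN1}. The constants in Theorems \ref{t3}
and \ref{t4} depend, through $f$, on the ratio of the period to the laminar
front width.

Unless stated otherwise, $C$ denotes constants that depend only on $f$ and
$d$ and may change from line to line.

\section{Preliminaries and a bound on the dissipation}\label{prelim}

For $t>0$ the functions $T-\chi$ and $\nabla T$ decay faster than
exponentially in $|x_1|$, which justifies the integrations by parts below.
As in \cite{CKOR}, we rely on the fact that $V$ controls both reaction and
dissipation. Put
\[
{\cal E}(t)=\int_\Omega\big(|\nabla T|^2+f(T)\big),\qquad
R(t)=\int_0^tV+\|T_0-\chi\|_1+4K_u\sqrt t .
\]

\begin{lemma}\label{l1}
For every flow, steady or not,
\[
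\|T(t)-\chi\|_1\le R(t),\qquad \int_0^t{\cal E}\le2R(t),\qquad
{\cal E}(t)\ge2\int_0^1\sqrt f .
\]
\end{lemma}
{\bf Proof.} Let $h$ solve (\ref{eq}) without reaction, with $h(0)=\chi$.
Since $u_1$ has mean zero on each cross-section,
\begin{equation}\label{poinc}
\Big|\int_\omega u_1h^2\Big|\le2C_\omega\|u_1\|_\infty
\|\nabla h\|_{L^2(\omega)}\|h\|_{L^2(\omega)} .
\end{equation}
Hence $J=\int h^2e^{2\lambda x_1}$, $\lambda>0$, obeys
\[
J'=\int\big(-2|\nabla h|^2+(4\lambda^2+2\lambda u_1)h^2\big)e^{2\lambda x_1}
\le4K_u^2\lambda^2J,\qquad J(0)=\frac1{2\lambda}.
\]
Take $\lambda=(2K_u\sqrt t)^{-1}$. Conservation of mass and the
Cauchy--Schwarz inequality give
\[
\|h(t)-\chi\|_1=2\int_{x_1>0}h\le2\Big(\frac J{2\lambda}\Big)^{1/2}
\le4K_u\sqrt t .
\]
The linear evolution contracts $L^1$, so Duhamel's formula yields the first
claim. The second follows from
\[
\frac d{dt}\int T(1-T)=2\int|\nabla T|^2+\int(1-2T)f(T)
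\]
and $T(1-T)\le|T-\chi|$. For the third, integrate
$|\nabla T|^2+f(T)\ge2\sqrt{f(T)}\,|\partial_1T|$ in $x_1$. $\Box$

\medskip
In the rest of this section the flow is periodic. It is convenient to
separate the position $s\in\R$ along the cylinder from the position
$y\in\Tm^d$ in the cell. Let $e$ be the first coordinate vector and
$D=\nabla_y+e\,\partial_s$. A function $U(t,s,y)$ solves
\begin{equation}\label{two}
U_t+u(y,t)\cdot DU=D^2U+f(U)
\end{equation}
exactly when $U(t,x_1-\sigma,x)$ solves (\ref{eq}) for each $\sigma$. We
write $\iint$ for the integral over $\R\times\Tm^d$, and a bar for the
average in $y$. The integral $\iint$ is the average over $\sigma\in[0,1)$ of
the corresponding integrals over $\Omega$.

The {\it step solution} of (\ref{two}) has $U(0)=1_{\{s<0\}}$. It is
non-increasing in $s$ by the comparison principle. Any solution $T$ lies
between fixed integer translates of $U(t,x_1-\sigma,x)$. Therefore
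\begin{equation}\label{mass}
\int_0^tV=\iint\big(U(t)-1_{\{s<0\}}\big)+O(1),
\end{equation}
and Lemma \ref{l1} holds for $U$, with $D$ in place of $\nabla$ and
$R(t)=\int_0^tV+O(1+\sqrt t)$. These error terms may depend on $u$ and $T_0$.

Let $Y,Y'\in\Tm^d$ be the positions of the particle at times $t$ and $t+1$.
Both are uniformly distributed, and $\E\xi=0$. The evolution (\ref{two})
without reaction, from $t$ to $t+1$, is
\[
(Pg)(s,y)=\E[g(s-\xi,Y)\mid Y'=y].
\]
The joint density of $(Y,Y')$ is bounded by a constant $C_0=C_0(d)\ge1$.
This is Nash's estimate \cite{N}; see also \cite{CKRZ}. Its proof uses only
the $L^1$ contraction, the energy identity and duality, so the bound holds
for every incompressible drift. Thus
\begin{equation}\label{nash}
\E[g(Y)\mid Y'=y]\le C_0\,\bar g\qquad\hbox{for }g\ge0 .
\end{equation}

\begin{lemma}\label{l2}
Let $F\ge f$ be convex on $[0,1]$, with Lipschitz constant $L_F$. Every
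solution $0\le U\le1$ of (\ref{two}) satisfies
\[
PU(t)\le U(t+1)\le P\big[U(t)+e^{L_F}F(U(t))\big].
\]
\end{lemma}
{\bf Proof.} Let $P_{t,r}$ be the linear evolution from $t$ to $r$, so that
\[
U(r)=P_{t,r}U(t)+\int_t^rP_{r',r}f(U(r'))\,dr' .
\]
This gives the first inequality. Jensen's inequality gives
\[
F(U(r))\le P_{t,r}F(U(t))+L_F\int_t^rP_{r',r}F(U(r'))\,dr'.
\]
Hence $g(r)=P_{r,t+1}F(U(r))$ satisfies $g(r)\le g(t)+L_F\int_t^rg$, and so
$g(r)\le e^{L_F}g(t)$ for $r\le t+1$. Insert this in the formula for
$U(t+1)$. $\Box$

\medskip
For steady flows we use the following known facts. For an ignition reaction
there is a unique speed $c=c^*>0$ with a front $U(s-ct,y)$ solving
(\ref{two}). The profile is $C^1$, decreases in $s$, and tends uniformly to
$1$ and $0$ as $s\to-\infty$ and $s\to+\infty$ \cite{X,BH}. If $\theta=0$,
the minimal speed $c^*$ is the increasing limit of the speeds of ignition
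reactions obtained by cutting $f$ off near $0$ \cite{BH}. In both cases
$T\to1$ uniformly in $x_1\le(c^*-\eps)t$ and $T\to0$ uniformly in
$x_1\ge(c^*+\eps)t$ \cite{W,AG}. Together with the exponential bounds of
\cite[Lemma 1]{CKOR}, this gives $\langle V\rangle_t\to c^*$. In particular
$c^*$ is monotone in $f$, and $c^*\ge\int_0^1\sqrt f$ by Lemma \ref{l1}.

Let $\kappa(\mu;u)$ be the principal eigenvalue of
$(\nabla-\mu e)^2-u\cdot\nabla+\mu u_1$ on $\Tm^d$. Multiplying the
eigenvalue equation by the eigenfunction and arguing as in (\ref{poinc}), we
see that $\kappa(\mu;u)\le O(\mu^2)$.

\begin{lemma}\label{l3}
Let $(c,U)$ be the front for an ignition reaction. For every concave
non-decreasing $G\in C^{1,1}$,
\begin{equation}\label{ident}
\iint\big(G'(U)f(U)-G''(U)|DU|^2\big)=c\,(G(1)-G(0)).
\end{equation}
In particular $\iint f(U)=c$ and $\iint|DU|^2\le c/2$. If $\mu>0$ and
$\kappa(\mu;u)<c\mu$, as is the case for small $\mu$, then
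$U=O(e^{-\mu s})$.
\end{lemma}
{\bf Proof.} The integrand in (\ref{ident}) is non-negative and equals
$(-c\partial_s+u\cdot D-D^2)G(U)$. Integrate it against cut-offs in $s$ that
increase to $1$, and use $\bar u_1=0$. The two special cases come from $G=T$
and $G=T-T^2/2$.

If $\varphi>0$ is the principal eigenfunction, then $e^{-\mu s}\varphi(y)$ is
a strict supersolution of the front equation without reaction. Choose $s_0$
with $f(U)=0$ for $s\ge s_0$, and a multiple of this supersolution that
exceeds $U$ at $s_0$. The difference between $U$ and that multiple tends to
$0$ at $+\infty$ and has no positive maximum in $s>s_0$. $\Box$

\section{Percolating flows}\label{perc}

First integrals were used as test functions for the KPP eigenvalue problem
in \cite{BHN2}. We test the nonlinear equation instead, after discarding
the temperatures at which the reaction is weak.

\medskip\noindent
{\bf Proof of Theorem \ref{t1}.} The field $wu$ is divergence free and
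tangent to the boundary, so its flux does not depend on $x_1$. Fix a smooth
non-decreasing $G$ with $G(0)=0$, $G(1)=1$ and $G'$ compactly supported in
$(\theta,1)$. The function $S=G(T)$ solves
\[
S_t+u\cdot\nabla S-\Delta S=G'(T)f(T)-G''(T)|\nabla T|^2 .
\]
Since $S$ tends to $1$ on the left and to $0$ on the right,
$\int wu\cdot\nabla S=-{\cal F}(w)$. Therefore
\[
\frac d{dt}\int(S-\chi)w={\cal F}(w)-\int\nabla S\cdot\nabla w
+\int w\big(G'(T)f(T)-G''(T)|\nabla T|^2\big).
\]
The reaction is bounded below on the support of $G'$, so
\[
|\nabla S|\le G'(T)(1+|\nabla T|^2)\le C(f(T)+|\nabla T|^2).
\]
The last two integrals are thus at most $C{\cal E}$ in absolute value. Also
$|S-\chi|\le C|T-\chi|$. Integrating in time and applying Lemma \ref{l1}, we
obtain $t|{\cal F}(w)|\le CR(t)$. $\Box$

\medskip\noindent
{\it Remark.} The tubes in \cite[Theorem 6]{CKOR} have the form
$|\rho-c_j|\le h_j$, where $\rho$ is constant on streamlines and
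$|\nabla\rho|$ is bounded. On each tube let $w$ be a fixed multiple of
$\pm\min(1,h_j-|\rho-c_j|)$, signed by the direction of the flow, and let
$w=0$ elsewhere. Theorem \ref{t1} bounds $\langle V\rangle_\infty$ from below
by a multiple of $H^{-1}\sum_j\min(1,h_j)\Phi_j$, where $\Phi_j$ is the flux
through the middle half of the $j$th tube. The other hypotheses of
\cite{CKOR} are not needed, and $\min(1,h_j)$ replaces their factor
$(1+h_j^{-2})^{-1}$. This better dependence on the width goes back to
\cite{KR}. On the other hand, the bound in \cite{CKOR} is uniform in the
initial data, while ours has a transient term.

\medskip\noindent
{\bf Proof of Theorem \ref{t2}.} Suppose $\Phi>0$. Let ${\cal O}$ be the
component of $\{|\Psi|<\Phi\}$ that contains the lower wall. It does not
meet the upper wall, and $|\Psi|=\Phi$ on its boundary relative to the closed
strip. For $0\le r\le\Phi$ put
\[
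g(r)=\min\Big(1,\frac r{\|u\|_\infty},\frac{\Phi-r}{\|u\|_\infty}\Big),
\qquad w={\rm sgn}(\Psi)\,g(|\Psi|)\,1_{\cal O}.
\]
Then $w$ is admissible in Theorem \ref{t1} for the flow $Au$. The function
equal to $\int_0^{|\Psi|}g$ in ${\cal O}$ and to $\int_0^\Phi g$ elsewhere is
Lipschitz, and its $x_2$ derivative is $u_1w$. Hence
\[
{\cal F}(w)=\frac AH\int_0^\Phi g\ge\frac{A\Phi}{4H}
\min\Big(1,\frac\Phi{\|u\|_\infty}\Big),
\]
which proves the lower bound.

Now let $u$ be stationary and ergodic. Then $\Phi$ and $\|u\|_\infty$ are
deterministic. Fix $\eps>\Phi$. Almost surely some path between the walls
has $|\Psi|<\eps$ on it, and by ergodicity such paths occur arbitrarily far
out in both directions. Let $E$ be the set of $x_1$ for which the strip
contains one such path over $[x_1-b,x_1]$ and one over $[x_1,x_1+b]$. Choose
$b$ so large that $\Pm(0\in E)\ge1/2$, and put $\rho(x_1)=\int_0^{x_1}1_E$.
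By the ergodic theorem, $\rho(x_1)/x_1$ tends to $\Pm(0\in E)$ as
$x_1\to\pm\infty$.

Let ${\cal O}_j$ be the components of $\{|\Psi|>\eps\}$. If the projection of
${\cal O}_j$ on the axis meets $E$, it has length at most $2b$. Otherwise
$\rho$ is constant on it. In either case there is a constant $\rho_j$ with
$|\rho-\rho_j|\le2b$ on ${\cal O}_j$. Let $\zeta$ equal $1$ on
$[-\eps,\eps]$, vanish outside $[-2\eps,2\eps]$, and be linear in between.
Define
\[
\sigma=\zeta(\Psi)\rho+(1-\zeta(\Psi))\rho_j\ \hbox{ in }{\cal O}_j,\qquad
\sigma=\rho\ \hbox{ elsewhere}.
\]
Then $|\sigma-\rho|\le2b$ and $|\nabla\sigma|\le M:=1+2b\|u\|_\infty/\eps$.
Moreover
\[
u\cdot\nabla\sigma=\rho'(x_1)\,\partial_2\Gamma,\qquad
\Gamma=\int_0^\Psi\zeta ,
\]
where $|\Gamma|\le2\eps$ and $\Gamma=0$ on the walls.

Put $k=M+2\eps A$, $\lambda=1/k$ and $J=\int T^2e^{2\lambda\sigma}$. We have
\[
\tfrac12J'=\int\big(Tf(T)-|\nabla T|^2-2\lambda T\nabla T\cdot\nabla\sigma
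+\lambda AT^2\rho'\partial_2\Gamma\big)e^{2\lambda\sigma}.
\]
After an integration by parts in $x_2$, the last term contributes at most
$4\eps A\lambda\int(T|\nabla T|+\lambda MT^2)e^{2\lambda\sigma}$. Hence
$\frac12J'\le(L+2\lambda^2k^2)J=(L+2)J$. Since $\sigma\ge x_1/3$ for large
$x_1$, the Cauchy--Schwarz inequality gives
\[
\int_{x_1>a}T=O\big(e^{(L+2)t-\lambda a/3}\big).
\]
The choice $a=3(L+2)kt$ shows that
$\limsup_t\langle V\rangle_t\le3(L+2)(M+2\eps A)$. Divide by $A$, let
$A\to\infty$, and then let $\eps$ decrease to $\Phi$. $\Box$

\section{Time dependent periodic flows}\label{timedep}

The lower bounds in Theorems \ref{t3} and \ref{t4} come from one lemma. A
particle that moves far to the right must either pass from hot fluid to
cold, or start or finish where an isotherm has been drawn far out of
position. The burning rate limits both possibilities. Bounds on the front
width in terms of its speed were used for a similar purpose, in two
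dimensions, in \cite{Z2}.

Let $U$ be the step solution or an ignition front, and fix levels
$0<\eta_1<\eta_2<\eta_3<\eta_4<1$. Identify $\Tm^d$ with
$Q=[0,1)\times\Tm^{d-1}$ and put
\[
a_i(t,y)=\sup\{s:\ U(t,s+y_1,y)>\eta_i\}.
\]
Let $b(t)$ be a lower quartile of $a_1(t,\cdot)$, so that
$|\{a_1\le b\}|\ge1/4$ and $|\{a_1\ge b\}|\ge3/4$. Set
\[
N(t)=\iint\big(\min(U,\eta_2)-\eta_21_{\{s<0\}}\big),\qquad
M(t)=\big|\{\eta_1<U\le\eta_4\}\big|,
\]
\[
{\cal D}_i(t)=(\eta_{i+1}-\eta_i)^{-2}\iint_{\eta_i<U<\eta_{i+1}}|DU|^2 .
\]

\begin{lemma}\label{l4}
Let $0\le\alpha\le2/d$ and $\alpha<1$. For every event $\A$ of probability
$p$,
\begin{align*}
\E[\xi(t);\A]\le{}&\frac{N(t+1)-N(t)}{\eta_3-\eta_2}
+p\big(b(t+1)-b(t)+2M(t)+1\big)\\
&+C_{\alpha,d}\,p^\alpha\big({\cal D}_1(t+1)+{\cal D}_3(t)\big).
\end{align*}
\end{lemma}
{\bf Proof.} Any numbers $v,v'$ satisfy
\[
1_{\{v'\le\eta_2\}}(v-\eta_2)_+\le\min(v',\eta_2)-\min(v,\eta_2)
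+1_{\{v'\le\eta_2\}}(v-v').
\]
Take $v=U(t,s-\xi,Y)$ and $v'=U(t+1,s,Y')$, take expectations, and integrate
in $s$. The last term has non-positive expectation because
$PU(t)\le U(t+1)$. The first two terms on the right give
$N(t+1)-N(t)-\eta_2\E\xi$, and $\E\xi=0$. The left side is at least
$\eta_3-\eta_2$ whenever $a_2(t+1,Y')+Y_1'<s<a_3(t,Y)+Y_1+\xi$. Therefore
\begin{equation}\label{doob}
\E\big(\xi-1+a_3(t,Y)-a_2(t+1,Y')\big)_+\le
\frac{N(t+1)-N(t)}{\eta_3-\eta_2}.
\end{equation}

Next we estimate $a_2$, at time $t+1$. For $s>b$ the function
\[
g_s(y)=\min\big((U(s+y_1,y)-\eta_1)_+,\ \eta_2-\eta_1\big)
\]
vanishes on at least a quarter of $Q$ and equals $\eta_2-\eta_1$ on
$\{a_2>s\}$. The Sobolev--Poincar\'e inequality in $Q$, with exponent
$2/(1-\alpha)$, gives
\[
|\{a_2>s\}|^{1-\alpha}\le C_{\alpha,d}(\eta_2-\eta_1)^{-2}\|\nabla g_s\|_2^2 .
\]
Also $\Pm(\A\cap\{a_2(Y')>s\})\le p^\alpha|\{a_2>s\}|^{1-\alpha}$.
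Integration over $s>b$ yields
\begin{equation}\label{tail1}
\E\big[(a_2(t+1,Y')-b(t+1))_+;\A\big]\le C_{\alpha,d}\,p^\alpha{\cal D}_1(t+1).
\end{equation}
Let $b'$ be an upper quartile of $a_4(t,\cdot)$. The same argument, applied
to $\eta_4-U$ for $s<b'$, gives
\begin{equation}\label{tail2}
\E\big[(b'-a_3(t,Y))_+;\A\big]\le C_{\alpha,d}\,p^\alpha{\cal D}_3(t).
\end{equation}
Finally, $a_1-a_4\ge b(t)-b'$ on at least half of $Q$, while $a_1\ge a_4$
and $\int_Q(a_1-a_4)=M(t)$. Thus $b(t)-b'\le2M(t)$. Adding this to
(\ref{doob})--(\ref{tail2}) proves the lemma. $\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{t3}.} Let $U$ be the step solution. Fix the
levels $\eta_i$ in $(\theta,1)$, so that
$M+{\cal D}_1+{\cal D}_3\le C{\cal E}$. Let $\A$ be an event of probability
$1/2$ on which $\xi$ is at least a median $z$, and off which it is at most
$z$. Since $\E\xi=0$, we have $|z|\le\E|\xi-z|$ and
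$\E[\xi;\A]=\frac12\E|\xi-z|\ge\Lambda/4$. Lemma \ref{l4} with $\alpha=0$
gives
\[
\frac{\Lambda(r)}4\le\frac{N(r+1)-N(r)}{\eta_3-\eta_2}+\frac{b(r+1)-b(r)}2
+C\big(1+{\cal E}(r)+{\cal E}(r+1)\big).
\]
The definitions imply $|N|+|b|\le1+C\|U-1_{\{s<0\}}\|_1$. Integrate over
$0<r<t-1$. The differences telescope, and Lemma \ref{l1}, which also gives
$t\le CR(t)$, shows that $\int_0^{t-1}\Lambda\le CR(t)$. As $\Lambda$ is
bounded, the lower bound follows.

Now let $\theta>0$. Fix $r\in[0,1]$, and put
\[
U_n=U(r+n),\qquad W_n=U_n+K(U_n-\theta)_+,\qquad K=Le^L .
\]
Lemma \ref{l2} with $F=L(T-\theta)_+$ gives $U_{n+1}\le PW_n$. Let
$\eta=\theta/C_0$ and
\[
{\cal N}_n=\min_{a\in\R}\Big(\eta a+\int_a^\infty\bar W_n\,ds\Big).
\]
Let $a$ be a minimizer, and write $\xi=\xi(r+n)$. Since $W_n$ is
non-increasing in $s$, we have $\bar W_n(s)\le\eta$ for $s>a$. As
$W_n\le1+K$,
\[
\int_a^\infty\bar U_{n+1}\le\E\int_{a-\xi}^\infty W_n(s,Y)\,ds
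\le\int_a^\infty\bar W_n+(1+K)\E\xi_+ .
\]
For $s>a$ we split according to whether $s-\xi>a$, and use (\ref{nash}):
\[
U_{n+1}(s,y)\le(1+K)\Pm(\xi\ge s-a\mid Y'=y)+C_0\eta .
\]
Because $C_0\eta=\theta$, this implies
\[
\int_a^\infty\overline{(U_{n+1}-\theta)_+}\le(1+K)\E\xi_+ .
\]
Using the same $a$ in the definition of ${\cal N}_{n+1}$, we find
\[
{\cal N}_{n+1}\le{\cal N}_n+(1+K)^2\Lambda(r+n).
\]
Moreover $\iint(U_n-1_{\{s<0\}})\le a+\int_a^\infty\bar U_n\le{\cal N}_n/\eta$,
and ${\cal N}_0$ is bounded uniformly in $r$. By (\ref{mass}),
\[
\int_0^nV\le C\sum_{j<n}\Lambda(r+j)+O(1).
\]
Averaging over $r\in[0,1]$ completes the proof. $\Box$

\medskip\noindent
{\it Example.} The particle is uniformly distributed in the cell at all
times, so $\Lambda(t)\le2+\int_t^{t+1}\|u_1\|_{L^1(\Tm^d)}$. For ignition
reactions the upper bound by $\|u_1\|_\infty$ in \cite{CKOR} can therefore be
replaced, up to a constant, by the mean absolute velocity. Consider a thin
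jet in dimension $d\ge3$,
\[
u=\big(ar^{1-d}g(x'/r)-a\big)e,\qquad x=(x_1,x'),\quad a>0,\quad r\le1/8,
\]
where $g\ge0$ is smooth, is supported in the unit ball and has integral one.
Here $\Lambda\le2+2a$. The function $w=(1/4-|x'|)_+$ has
${\cal F}(w)\ge a/16$. Hence the ignition speed is comparable to $1+a$,
uniformly in $r$. The effective diffusivity $1+\|\nabla\Delta^{-1}u_1\|_2^2$,
in contrast, tends to infinity as $r\to0$.

\section{Steady periodic flows and positive reactions}\label{steady}

We prove Theorem \ref{t4}. Fix $\eta_0\le1/2$ such that $f(T)/T^m$ is
non-decreasing on $(0,\eta_0]$.

\medskip\noindent
{\bf Proof of the lower bound.} Let $\Pm(\A)=p>0$ and $\eta=\Theta(p)$. We
must show that $\E[\xi;\A]\le Cc^*\eta$. If $\eta\ge\eta_0/16$, this follows
from $\E|\xi|\le Cc^*$, which is Theorem \ref{t3}. Otherwise $f(\eta)=p$. Let
$(c,U)$ be the front for a cut-off that agrees with $f$ on $[\eta,1]$, so
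that $c\le c^*$. Take the levels
\[
(\eta_1,\eta_2,\eta_3,\eta_4)=(\eta,\ 2\eta,\ \eta_0/4,\ \eta_0/2).
\]
For $\eta\le\lambda\le1/2$, use (\ref{ident}) with $G'$ equal to $1$ on
$[0,\lambda]$, to $0$ on $[2\lambda,1]$, and linear in between. This gives
\[
\iint_{\eta<U\le\lambda}f(U)+\frac1\lambda\iint_{\lambda<U<2\lambda}|DU|^2
\le\frac32c\lambda .
\]
Thus ${\cal D}_1,{\cal D}_3\le3c/2$. If $2^j\eta<\eta_0/2$, then
$f\ge2^{jm}p$ on $(2^j\eta,2^{j+1}\eta]$, and so
\[
p\,\big|\{2^j\eta<U\le2^{j+1}\eta\}\big|\le3c\eta\,2^{j(1-m)} .
\]
Summing over $j\ge0$, we get $pM\le Cc\eta$. For a front,
$N(t+1)-N(t)=2\eta c$ and $b(t+1)-b(t)=c$. Lemma \ref{l4} now gives
\[
\E[\xi;\A]\le Cc\,(\eta+p+p^\alpha)+p .
\]
Choose $\alpha=2/d$ if $d\ge3$ and $\alpha=1/m$ if $d=2$. The assumptions on
$f$ imply $p\le p^\alpha\le C\eta$. Since $c^*\ge\int_0^1\sqrt f$, the claim
follows. $\Box$

\medskip\noindent
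{\bf Proof of the upper bound.} We compare the front with a solution of the
reaction equation alone. Extend $f|_{[0,\eta_0]}$ to $f_1$ by setting
$f_1(T)=f(\eta_0)(T/\eta_0)^m$ for $T\ge\eta_0$, and put
\[
F(T)=C_1\int_0^{2T}\frac{f_1(r)}r\,dr .
\]
Then $F$ is convex, $F(T)/T^m$ is non-decreasing, and
$F(T)\le C_1f_1(2T)$. For large $C_1$ we also have $F\ge f$ on $[0,1]$. Let
\[
\phi'=-F(\phi),\qquad\phi(0)=1 .
\]
The function $\phi^{1-m}$ is positive and concave on $[0,\infty)$. Hence
\begin{equation}\label{doubling}
\phi(z/2)\le C\phi(z),
\end{equation}
and $\phi$ decays no faster than a power. We also have
\begin{equation}\label{theta}
\Theta(p)\le C(\phi(z)+pz)\qquad\hbox{for all }z\ge0 .
\end{equation}
Indeed, $\eta=\frac12\min(\Theta(p),\eta_0)$ satisfies $F(\eta)\le C_1p$. So
either $\phi(z)\ge\eta/2$, or $\phi$ has fallen from $\eta$ to $\eta/2$
before time $z$, which takes time at least $\eta/(2C_1p)$.

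Let $(c,U)$ be the front for any cut-off of $f$, and put
$\eps=\|\xi\|_f/c$. It suffices to bound $\eps$ from below, so we may assume
that it is small. From now on measure $s$ and $\xi$ in units of $c$.
Applying (\ref{theta}) with $p=\Pm(\xi>z)$, we obtain
\begin{equation}\label{xitail}
\E(\xi-z)_+\le\eps\Theta(p)-pz\le C\eps\phi(z),\qquad z\ge0 .
\end{equation}
Lemma \ref{l2} gives
\begin{equation}\label{rec}
U(s-1,y)\le PW(s,y),\qquad W=U+e^{L_F}F(U)\le CU .
\end{equation}
Let $\delta\in(0,1)$ be small. The front decays exponentially by
Lemma \ref{l3}, so by continuity it can be translated to satisfy
\begin{equation}\label{touch}
\sup_{s\ge0}\frac{\bar U(s)}{\phi(s)}=\delta .
\end{equation}
For $s\ge0$ let $h_s(y)=\Pm(\xi>s/2\mid Y'=y)$. By monotonicity,
(\ref{rec}), (\ref{nash}) and (\ref{doubling}),
\begin{equation}\label{point}
U(s,y)\le Ch_s(y)+C\bar U(s/2)\le Ch_s(y)+C\delta\phi(s).
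\end{equation}

Integrate (\ref{rec}) over $(s,\infty)\times\Tm^d$ and cancel
$\int_s^\infty\bar U$. This gives
\begin{equation}\label{flux}
\bar U(s)\le\int_{s-1}^s\bar U\le C\int_s^\infty\overline{F(U)}
+C\,\E\int_{s-\xi_+}^sU(s',Y)\,ds' .
\end{equation}
For small $\delta$, (\ref{point}) implies
\[
F(U)\le Ch_s+F(C\delta\phi)\le Ch_s-C\delta^m\phi' .
\]
Also $\int_s^\infty\bar h_{s'}\,ds'=2\E(\xi-s/2)_+$. By (\ref{xitail}) and
(\ref{doubling}), the first term on the right of (\ref{flux}) is at most
$C(\eps+\delta^m)\phi(s)$.

The expectation in the second term is at most
$\E(\xi-s/2)_++\E[\xi_+U(s/2,Y)]$. We use (\ref{point}) again, together with
\[
\E[\xi_+h_{s/2}(Y)]\le\E(\xi-s)_++s\,\Pm(\xi>s/4)\le9\,\E(\xi-s/8)_+ .
\]
By (\ref{xitail}), the second term is therefore at most $C\eps\phi(s)$.

Comparing with (\ref{touch}), we obtain $\delta\le C(\eps+\delta^m)$. Since
$m>1$, we can fix $\delta$ with $C\delta^m\le\delta/2$. Then
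$\eps\ge\delta/(2C)$, that is, $c\le C\|\xi\|_f$ in the original units.
Removing the cut-off completes the proof. $\Box$

\section{The limit of strong flows}\label{strong}

As in \cite{HZ}, we stretch the longitudinal variable and compare fronts of
a degenerate limit problem. The comparison in \cite{HZ} uses hypoelliptic
regularity, after an approximation of the shear profile. For a general flow
the limit problem is posed on $\I$, a space that can change completely under
a small perturbation of $u$. We therefore use a weighted energy form of the
sliding method of \cite{BN}, which needs no regularity of the fronts.

Let
\[
\kappa_\infty(\mu)=\sup_{w\in\I,\ \|w\|_2=1}
\int_{\Tm^d}\big(\mu u_1w^2-|\nabla w|^2\big),\qquad
\gamma_0=\inf_{\mu>0}\frac{f'(0)+\kappa_\infty(\mu)}\mu .
\]
We use two facts from \cite[Lemma 3.1 and its proof]{Z1}. First,
$\kappa(\mu/A;Au)\to\kappa_\infty(\mu)$ as $A\to\infty$, for each $\mu>0$.
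Second, $c^*(Au)/A\to\gamma_0$ for KPP reactions.

The function $\kappa_\infty$ is convex, non-negative and $O(\mu^2)$. Thus
$\gamma_0=0$ if $f'(0)=0$. If $f'(0)>0$, then $f(T)/(1+CT^\nu)$ is, for large
$C$, a KPP reaction below $f$ with the same slope at $0$. In all cases
$f\le2LT(1-T)$. It follows that
\begin{equation}\label{apriori}
\gamma_0\le\liminf_{A\to\infty}\frac{c^*(Au)}A\le
\limsup_{A\to\infty}\frac{c^*(Au)}A<\infty .
\end{equation}

A {\it limit profile} with speed $\gamma$ is a function $0\le U(X,y)\le1$ on
$\R\times\Tm^d$ with the following properties. It is non-increasing in $X$,
$\nabla_yU\in L^2$, $U(X,\cdot)\in\I$ for almost every $X$, and
\begin{equation}\label{limit}
\frac d{dX}\int(u_1-\gamma)Uw\,dy+\int\nabla_yU\cdot\nabla w\,dy
=\int f(U)w\,dy
\end{equation}
in the sense of distributions, for every $w\in\I$. Since $\nabla_yU\in L^2$,
the limits $U(\pm\infty)$ are constants. Taking $w=1$ gives
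\begin{equation}\label{jump}
\iint f(U)=\gamma\,\big(U(-\infty)-U(+\infty)\big),
\end{equation}
so both limits are zeros of $f$. We call $U$ a {\it limit front} if
$U(-\infty)=1$ and $U(+\infty)\le\theta$. We will prove that
\begin{equation}\label{formula}
\gamma^*=\min\{\gamma\ge\gamma_0:\ \hbox{there is a limit front with speed }
\gamma\}.
\end{equation}

For each large $A$ choose an ignition reaction $f_A\le f$, equal to $f$ on
$[1/A,1]$, whose front in the flow $Au$ has speed $c_A\ge c^*(Au)-1$. Write
the profile as $U_A(X,y)$ with $X=s/A$. With $\gamma_A=c_A/A$ and
$D_A=\nabla_y+A^{-1}e\,\partial_X$, it satisfies
\begin{equation}\label{scaled}
(u_1-\gamma_A)\partial_XU_A+Au\cdot\nabla_yU_A=D_A^2U_A+f_A(U_A).
\end{equation}
In the next three lemmas $A\to\infty$ along a sequence on which
$\gamma_A\to\gamma$.

\begin{lemma}\label{l5}
Translate the fronts so that $\bar U_A(0)=\beta$, with $\beta\in(0,1)$
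fixed. A subsequence converges almost everywhere to a limit profile $U$ with
speed $\gamma$, and
\[
U(+\infty)\le\beta\le U(-\infty),\qquad\iint|\nabla_yU|^2\le\gamma/2 .
\]
If $\beta>\theta$, then $U$ is a limit front.
\end{lemma}
{\bf Proof.} Monotonicity gives $\iint|\partial_XU_A|=1$, and Lemma \ref{l3}
gives $\iint|D_AU_A|^2\le\gamma_A/2$. Hence $U_A$ is bounded in $BV_{\rm loc}$.
Along a subsequence $U_A\to U$ almost everywhere and $D_AU_A\to\nabla_yU$
weakly in $L^2$. Dividing (\ref{scaled}) by $A$, we find
$u\cdot\nabla_yU=0$. Now test (\ref{scaled}) with $\rho(X)w(y)$, where
$\rho\in C_c^\infty$ and $w\in\I$. The term of order $A$ vanishes, and the
others converge to those of (\ref{limit}). The remaining claims follow from
monotonicity and the fact that $U(\pm\infty)$ are zeros of $f$. $\Box$

\medskip
Suppose now that $\gamma>\gamma_0$. The set of $\mu>0$ with
$\gamma\mu>f'(0)+\kappa_\infty(\mu)$ is open and non-empty. Fix
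$\lambda<\lambda_1<\lambda_2$ in it, and put
\[
q_\mu(w)=\int_{\Tm^d}\big(|\nabla w|^2+\mu(\gamma-u_1)w^2\big).
\]
For $\mu\in\{\lambda,\lambda_1\}$ and $w\in\I$, the form
$q_\mu(w)-f'(0)\|w\|_2^2$ dominates a positive multiple of $\|w\|_2^2$, and
hence of $\|w\|_{H^1}^2$. The Sobolev inequality gives
$\int_Ew^2\le C|E|^{1/d}\|w\|_{H^1}^2$. Thus there are $\eps,\beta_0\in(0,1)$
such that, for these two values of $\mu$,
\begin{equation}\label{coerc}
q_\mu(w)\ge\int(f'(0)+2\eps+L1_E)w^2\qquad\hbox{if }w\in\I,\ |E|\le\beta_0 .
\end{equation}
Choose $\eta\in(0,1)$ so that $f'\le f'(0)+\eps$ on $[0,\eta]$ and $f$ is
non-increasing on $[1-\eta,1]$.

\begin{lemma}\label{l6}
If $\gamma>\gamma_0$, there is a limit front $U$ with speed $\gamma$ such
that $\|U(X,\cdot)\|_2=O(e^{-\lambda_1X})$.
\end{lemma}
{\bf Proof.} Apply Lemma \ref{l5} with $\beta=\eta\beta_0$. The set
$E_A=\{y:U_A(0,y)>\eta\}$ then has measure at most $\beta_0$. For large $A$
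we have $\kappa(\lambda_2/A;Au)<\gamma_A\lambda_2$. By Lemma \ref{l3}, the
functions
\[
v_A(y)=\int_\R e^{\lambda_1X}U_A\,dX,\qquad
g_A(y)=\int_\R e^{\lambda_1X}f_A(U_A)\,dX
\]
are bounded for each such $A$. From (\ref{scaled}),
\begin{equation}\label{laplace}
\lambda_1(\gamma_A-u_1)v_A+Au\cdot\nabla v_A
=(\nabla-\lambda_1A^{-1}e)^2v_A+g_A ,
\end{equation}
and $v_A\in H^2$ by elliptic regularity. Treating $X<0$ and $X\ge0$
separately, we get
\[
0\le g_A\le L/\lambda_1+(f'(0)+\eps+L1_{E_A})v_A .
\]

Suppose that $\|v_A\|_2\to\infty$ along a subsequence, and let
$w_A=v_A/\|v_A\|_2$. Multiplying (\ref{laplace}) by $v_A$ gives
\[
q_{\lambda_1}(w_A)\le\int(f'(0)+\eps+L1_{E_A})w_A^2+o(1).
\]
So a further subsequence converges weakly in $H^1$ and strongly in $L^2$ to
some $w$ with $\|w\|_2=1$. Dividing (\ref{laplace}) by $A\|v_A\|_2$ shows
that $w\in\I$. Lower semicontinuity and (\ref{coerc}) now give
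\[
q_{\lambda_1}(w)\le\limsup\int(f'(0)+\eps+L1_{E_A})w^2\le q_{\lambda_1}(w)-\eps,
\]
which is impossible. Hence $\|v_A\|_2$ is bounded.

By monotonicity $U_A(X,y)\le\lambda_1e^{-\lambda_1X}v_A(y)$. This proves the
decay of $U$, and so $U(+\infty)=0$. Then (\ref{jump}) gives
$\iint f(U)\ge\gamma\beta>0$. Therefore $U(-\infty)>\theta$, which forces
$U(-\infty)=1$. $\Box$

\begin{lemma}\label{l7}
If $\gamma>\gamma_0$, there is no limit front with speed $\gamma'<\gamma$.
\end{lemma}
{\bf Proof.} Suppose that $W$ is such a front, and take $U$ from
Lemma \ref{l6}. Put
\[
W_h(X,y)=W(X-h,y),\qquad Z=U-W_h,\qquad I(h)=\iint e^{2\lambda X}Z_+^2 .
\]
The function $I$ is finite, since $\lambda<\lambda_1$, and non-increasing. We
claim that for $h_1<h_2$,
\begin{align}
\frac{\gamma-\gamma'}2\big(I(h_1)-I(h_2)\big)
&+\int_{h_1}^{h_2}\!\!\int_\R e^{2\lambda X}q_\lambda(Z_+)\,dX\,dh\notag\\
&\le\int_{h_1}^{h_2}\!\!\iint e^{2\lambda X}\big(f(U)-f(W_h)\big)Z_+ .
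\label{slide}
\end{align}
To prove this, denote by a superscript $\delta$ the mollification in $X$ at
scale $\delta<1$. Subtracting the two mollified equations (\ref{limit}), we
get, for all $X$, $h$ and $w\in\I$,
\begin{align*}
\int\big[(u_1-\gamma)\partial_XZ^\delta-(\gamma-\gamma')\partial_hZ^\delta
\big]w&+\int\nabla_yZ^\delta\cdot\nabla w\\
&=\int\big(f(U)^\delta-f(W_h)^\delta\big)w .
\end{align*}
The positive part of a first integral is a first integral, so we may take
$w=e^{2\lambda X}Z_+^\delta(X,\cdot)$. Integrate over $h_1<h<h_2$ and a
bounded interval of $X$, and let the interval increase to $\R$. The boundary
terms vanish by the decay of $U$. Where $Z^\delta>0$, both $f(U)^\delta$ and
$f(W_h)^\delta$ lie in $[0,LU^\delta]$. All resulting integrands except the
gradient term are therefore dominated by a multiple of
$e^{2\lambda X}U(X-1,y)^2$. Letting $\delta\to0$, with Fatou's lemma for the
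gradient term, gives (\ref{slide}).

Choose $b$ so that $\bar U(X)\le\eta\beta_0$ for $X\ge b$ and
$1-\bar W(X)\le\eta\beta_0$ for $X\le-b$. Let $h\ge2b$. For each $X$, either
$X\ge b$ or $X-h\le-b$. So there is a set $E\subset\Tm^d$ with
$|E|\le\beta_0$, outside which either $U(X,\cdot)\le\eta$ or
$W_h(X,\cdot)\ge1-\eta$. By the choice of $\eta$,
\[
\big(f(U)-f(W_h)\big)Z_+\le(f'(0)+\eps+L1_E)Z_+^2 .
\]
Inequalities (\ref{coerc}) and (\ref{slide}) now give
$\eps\int_{h_1}^{h_2}I\le0$ whenever $h_1\ge2b$. Thus $I(h)=0$ for $h>2b$.

For any $h_1<h_2=2b+1$, inequality (\ref{slide}) and $q_\lambda\ge0$ imply
\[
I(h_1)\le\frac{2L}{\gamma-\gamma'}\int_{h_1}^{h_2}I(h)\,dh .
\]
By Gronwall's inequality $I\equiv0$, so $U\le W_h$ for every $h$. Letting
$h\to-\infty$ we get $U\le\theta$, which contradicts $U(-\infty)=1$. $\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{t5}.} Let $\gamma$ be any limit point of
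$c^*(Au)/A$. By (\ref{apriori}) and Lemma \ref{l5}, it belongs to the set in
(\ref{formula}). It is the least element of that set: this is clear if
$\gamma=\gamma_0$, and follows from Lemma \ref{l7} if $\gamma>\gamma_0$.
Hence there is only one limit point, and (\ref{formula}) holds.

Suppose that $\gamma^*=0$. The limit front of Lemma \ref{l5} has
$\nabla_yU=0$, and $f(U)=0$ by (\ref{jump}). It is a non-constant function of
$X$ alone, so (\ref{limit}) forces $\int u_1w=0$ for all $w\in\I$.

Conversely, suppose that all these integrals vanish. Bounded functions are
dense in $\I$, and their squares belong to $\I$. Hence
$\kappa_\infty\equiv0$. The limit is then zero for the KPP reaction
$2LT(1-T)$, and by comparison $\gamma^*=0$. $\Box$

\end{document}
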